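\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{float,algorithm,algpseudocode,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sd}{sd}

\title{\bf Polytope volume at nearly linear cost per $\epsilon^{-2}$\\ via the hardening of soft walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of estimating, up to a factor $1\pm\epsilon$, the volume of a polytope in $\R^n$ given by $m$ linear inequalities. We give a randomized algorithm that uses $\tO(mn^{\omega}+mn^{\omega-1}\epsilon^{-2})$ arithmetic operations, where $\omega$ is the matrix multiplication exponent. It needs neither a rounded input nor a warm start. With rectangular matrix multiplication, the same algorithm uses $\tO(mn^{1+\gamma}\epsilon^{-2}+m\,\mathrm{poly}(n))$ operations for every fixed $\gamma>0$. The coefficient of $\epsilon^{-2}$ is thus nearly the size of the input, whereas it is at least $mn^3$ for earlier algorithms based on membership tests. Any further polynomial saving in this coefficient would beat the Monte Carlo rate $\epsilon^{-2}$ itself, for all polytopes.

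The algorithm replaces each inequality by a soft exponential wall and anneals the steepness $p$ of the walls. Doubling $p$ is accounted for with about $n/(p\epsilon^2)$ samples, and we show that a sample costs about $p$ matrix-vector products. The analysis uses the centered logarithmic Brunn--Minkowski inequality, and an integration by parts showing that stationary Hamiltonian trajectories can be integrated with nearly dimension-free steps.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Volume computation has been a test problem for randomized algorithms since the work of Dyer, Frieze and Kannan \cite{DFK}. We study it for explicitly given polytopes. Below, $B$ is the Euclidean unit ball.

\begin{problem}[\bf Computing the volume of a polytope]\label{prob}
Given $\epsilon\in(0,\frac12)$, a polytope $K=\{x\in\R^n:Ax\le b\}$ with $A\in\R^{m\times n}$, and numbers $r,R>0$ with $rB\subseteq K\subseteq RB$, output a number between $(1-\epsilon)\Vol(K)$ and $(1+\epsilon)\Vol(K)$.
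\end{problem}

\noindent
Mangoubi and Vishnoi \cite{MV} solved Problem \ref{prob} in $\tO(mn^{4.5}+mn^4\epsilon^{-2})$ operations, by making a step of the ball walk cheaper than a full membership test. Later work reduced the cost of rounding, which is responsible for the first term \cite{JLLV,LPST}, and made tests cheaper by batching them \cite{JLLV}. The second term comes from the $n^3\epsilon^{-2}$ membership tests of Gaussian cooling \cite{CV}. Even at one operation per inequality per test, these cost $mn^3\epsilon^{-2}$.

We show that the coefficient of $\epsilon^{-2}$ can be brought down to nearly $mn$, the cost of reading the input once. By a \emph{product} we mean the multiplication of a vector by $A$, by $A^\top$ or by an $n\times n$ matrix. We let $\omega>2$ be any number for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. One may take $\omega=2.372$ \cite{ADVXXZ}, or any $\omega>9/4$ by the preprint \cite{OAImm}. The notation $\tO$ hides powers of $\log\frac{mR}{r\epsilon}$.

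\begin{theorem}[\bf Main theorem: Computing the volume]\label{thm:main}
There is a randomized algorithm that solves Problem \ref{prob} with probability at least $\frac34$ using $\tO(n^2+n\epsilon^{-2})$ products. Its total number of arithmetic operations is
\begin{enumerate}
\item[(i)] $\tO(mn^{\omega}+mn^{\omega-1}\epsilon^{-2})$, and
\item[(ii)] $\tO(mn^{C(\gamma)}+mn^{1+\gamma}\epsilon^{-2})$ for every fixed $\gamma>0$, where $C(\gamma)$ depends only on $\gamma$.
\end{enumerate}
\end{theorem}

\noindent
By part (i), accuracy $\epsilon=n^{-1/2}$ costs no more than constant accuracy. Table \ref{table} compares the theorem with earlier bounds.

\paragraph{How far the bound can be improved.}
Multiplicativity of volume ties the coefficient of $\epsilon^{-2}$ to the exponent of $\epsilon$.

\begin{proposition}[\bf A barrier at $mn\epsilon^{-2}$]\label{prop:barrier}
Suppose that Problem \ref{prob} can be solved in $\tO(m^{\alpha}n^{\beta}\epsilon^{-2}+\mathrm{poly}(m))$ operations, for constants $\alpha,\beta\ge0$ with $\alpha+\beta<2$. Then it can be solved in $\tO(\mathrm{poly}(m)\,\epsilon^{-2+\theta})$ operations for some constant $\theta>0$.
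\end{proposition}

\noindent
So the total exponent of $m$ and $n$ in the last term of Theorem \ref{thm:main}(ii) is the best possible, unless the Monte Carlo rate can be beaten by a power of $\epsilon$ for every polytope.

\paragraph{Application to rounding and sampling.}
Following \cite{MV}, a body is in \emph{2-isotropic position} if its uniform distribution has covariance between $\frac14I$ and $4I$ and mean of norm at most $\frac15$.

\begin{corollary}[\bf Rounding and sampling]\label{cor:round}
In $\tO(mn^\omega)$ operations one can compute an affine map that puts $K$ in 2-isotropic position with probability at least $1-\epsilon$, and a point whose law is within TV distance $\epsilon$ of the uniform distribution on $K$.
\end{corollary}

\noindent
For rounding, the bounds of \cite{MV} and \cite{JLLV} are $\tO(mn^{4.5})$ and $\tO(mn^{3.7})$. For sampling, the corollary matches the bound $\tO(m^2n^{\omega-1})$ of Gu, Shi, Tian and Yang \cite{GSTY} when $m=O(n)$, and is smaller by a factor $m/n$ in general.

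\begin{table}[H]
\centering\small
\begin{tabular}{|l|c|}
\hline
Algorithm & number of arithmetic operations\\ \hline
Hit-and-run and simulated annealing \cite{LV06} & $mn^5\epsilon^{-2}$\\ \hline
Sublinear ball walk \cite{MV} and Gaussian cooling \cite{CV} & $mn^{4.5}+mn^4\epsilon^{-2}$\\ \hline
Riemannian HMC \cite{LV18} & $m^2n^{\omega-1/3}\epsilon^{-2}$\\ \hline
Batched ball walk \cite{JLLV} & $mn^{3.7}\epsilon^{-2}$\\ \hline
Cubic rounding \cite{LPST} and Gaussian cooling \cite{CV} & $n^3\epsilon^{-2}$ membership tests\\ \hline
\textbf{Theorem \ref{thm:main}(i)} & $mn^{\omega}+mn^{\omega-1}\epsilon^{-2}$\\ \hline
\textbf{Theorem \ref{thm:main}(ii)} & $mn^{C(\gamma)}+mn^{1+\gamma}\epsilon^{-2}$\\ \hline
\end{tabular}
\caption{\small Bounds for Problem \ref{prob}, with logarithmic factors omitted.}\label{table}
\end{table}

\paragraph{Key technical ideas.}
Annealing algorithms for volume draw about $n\epsilon^{-2}$ samples \cite{LV06,CV}, and each sample has to resolve the boundary of $K$ exactly. We arrange for most samples to see only a blurred boundary. Each inequality becomes a smooth penalty of steepness $p$, and $p$ grows from polylogarithmic to about $n$. Steep walls are expensive to simulate, but making them steeper changes the distribution very little, so few samples are needed there. The two effects cancel, and every doubling of $p$ costs $\tO(n\epsilon^{-2})$ products. All of these use the same few matrices, so they can be grouped into large matrix multiplications.

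\paragraph{What is not claimed.}
We count exact operations on real numbers, including exponentials, square roots, and uniform and Gaussian draws. We do not analyze bit complexity. The bounds (i) and (ii) rely on fast matrix multiplication, although the count of products does not. We do not claim that the additive terms are optimal, and Proposition \ref{prop:barrier} is a reduction rather than an unconditional lower bound.

\section{Our algorithms}

\paragraph{Notation.}
Let $a_j\neq0$ be the rows of $A$ and let $s_j(x)=b_j-\ip{a_j}{x}$ be the slacks. Note that $m>n$ and $b_j\ge r|a_j|$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $|u|_M=\sqrt{u^\top Mu}$, and $\sd$ for standard deviation. The letter $C$ denotes universal constants. Put
\[
\ell=\Big\lceil C_0\log\frac{mR}{r\epsilon}\Big\rceil,\qquad p_0=C_1\ell^2 .
\]
The constant $\kappa>0$ below is small, $C_1$ is large, and $C_0$ is chosen last. It is so large that $m$, $2np_0$, and every count of steps or samples below are at most $e^{\ell/4}$.

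A \emph{state} is a triple $(p,\lambda,c)$ with steepness $p\in[p_0,2np_0]$, Gaussian strength $\lambda\ge0$, and center $c$ in the interior of $K$. It defines
\begin{equation}\label{eq:state}
h_j=s_j(c),\qquad z_j(x)=\frac{p\,s_j(x)}{h_j},\qquad \psi_j=\frac{e^{-z_j}}{m},\qquad V(x)=\sum_{j=1}^m\psi_j(x)+\frac\lambda2|x|^2 .
\end{equation}
Let $Z=\int_{\R^n}e^{-V}$ and $\mu=e^{-V}/Z$. We call $\mu$ a \emph{soft polytope}. Its mean and covariance are $\bar x$ and $\Sigma$, and $w_j=\E_\mu\psi_j$. The state is \emph{calibrated} if $h_j/2\le s_j(\bar x)\le2h_j$ for all $j$. It is \emph{centered} if it is calibrated and $|c-\bar x|_{\Sigma^{-1}}\le\frac1{100}$. A \emph{frame} for the state is an $n\times n$ matrix $L$ with $\frac14\Sigma\preceq LL^\top\preceq4\Sigma$.

\paragraph{Algorithm 1 (Sampling).}
This is Hamiltonian Monte Carlo with random durations and a Taylor integrator. Its parameters are $T=p\ell$, step size $\Delta=\ell^{-5}$, order $k=5\ell$, and noise level $\eta=e^{-2\ell}$.

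\begin{algorithm}[H]
\caption{Sampling from a soft polytope}\label{alg:sample}
\textbf{input:} a state $(p,\lambda,c)$, a frame $L$, a point $x$
\begin{algorithmic}[1]
\State Pass to the coordinates $y$ given by $x=c+\kappa Ly/p$.
\For{$100\ell$ rounds}
\State Draw $v\sim N(0,I_n)$. Let $\tau=0$ with probability $\frac12$, and otherwise let $\tau$ be uniform on $[0,6T]$.
\State Cut $[0,\tau]$ at the multiples of $\Delta$ (one piece of length $0$ if $\tau=0$).
\For{each piece, of length $t$}
\State Let $\hat y$ be the degree-$k$ Taylor polynomial of the solution of $\ddot y=-\nabla V(y)$ started at $(y,v)$.
\State Set $(y,v)\gets(\hat y(t),\hat y'(t))+N(0,\eta^2I_{2n})$.
\EndFor
\EndFor
\State \textbf{output:} the point $x$ corresponding to $y$.
\end{algorithmic}
\end{algorithm}

\noindent
A \emph{batch of size $S$ from a seed $x$} consists of the outputs of $S$ independent runs of Algorithm \ref{alg:sample}, all started at $x$.

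\paragraph{Algorithm 2 (Volume).}
The schedule $(p_i,\lambda_i)_{i=0}^N$ is fixed in advance. It starts at $p_0$ and $\lambda_0=p_0/r^2$. While $\lambda_i>0$, keep $p_{i+1}=p_0$ and set
\[
\lambda_{i+1}=\begin{cases}(1-\kappa/\sqrt n)\lambda_i&\text{if }\lambda_i>\kappa/(nR^2),\\0&\text{otherwise.}\end{cases}
\]
Once $\lambda_i=0$, set $p_{i+1}=p_i\exp\big(\frac{\kappa}{\ell}\min\{1,\sqrt{p_i/n}\}\big)$, and stop at the first index $N$ with $\lambda_N=0$ and $p_N\ge np_0$. Thus
\begin{equation}\label{eq:phases}
\#\{i:p\le p_i<2p\}=\tO\big(\sqrt{n/p}\big)\qquad\text{for all }p\in[p_0,2np_0].
\end{equation}
We can therefore fix integers $S_i=\tO(\sqrt{n/p_i}\,\epsilon^{-2})$ with $\sum_{i=0}^N1/S_i\le\kappa\epsilon^2$. The subscript $i$ refers to the state $(p_i,\lambda_i,c_i)$.

\begin{algorithm}[H]
\caption{Volume}\label{alg:volume}
\begin{algorithmic}[1]
\State Set $c_0=0$ and $L=\lambda_0^{-1/2}I$. Create a pool of $3N+1$ independent seeds from $N(0,I/\lambda_0)$.
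\For{$i=0$ to $N-1$}
\State\label{l:mom} Remove a seed from the pool and draw from it a batch of size $Cn\ell^3$ for $\mu_i$. Let $c_{i+1}$ be its empirical mean and $L$ a Cholesky factor of its empirical covariance.
\State\label{l:up} Remove a seed, draw a batch of size $S_i$ for $\mu_i$, and let $U_i$ be its average of $e^{(V_i-V_{i+1})/2}$.
\For{each seed left in the pool}
\State\label{l:med} Draw from it a batch of odd size $C\ell$ for $\mu_i$. Select the point with the median value of $V_{i+1}-V_i$.
\State\label{l:move} Run Algorithm \ref{alg:sample} for $\mu_{i+1}$ from that point. Replace the seed by the output.
\EndFor
\State\label{l:down} Remove a seed, draw a batch of size $S_i$ for $\mu_{i+1}$, and let $D_i$ be its average of $e^{(V_{i+1}-V_i)/2}$.
\EndFor
\State\label{l:last} From the last seed draw a batch of size $S_N$ for $\mu_N$, and let $U_N$ be its average of $\mathbf 1_Ke^{V_N}$.
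\State \textbf{output:} $(2\pi/\lambda_0)^{n/2}\,U_N\prod_{i<N}U_i/D_i$.
\end{algorithmic}
\end{algorithm}

\noindent
The algorithm reports failure if some $c_i$ is not interior to $K$ or some $L$ is singular.

\section{Technical overview of our main result: Theorem \ref{thm:main}}

\paragraph{A first attempt.}
Replacing constraints by a penalty is a familiar device in sampling (see, e.g., \cite{BDMP}). With a single penalty it gains nothing here. Already for the cube, $Z$ approximates the volume only when $p$ is at least of order $n$. A trajectory then needs about $n$ steps to cross the body, and $n\epsilon^{-2}$ samples cost $n^2\epsilon^{-2}$ products.

\paragraph{Annealing the steepness.}
At steepness $p$, a typical point is in contact with about $n/p$ walls, however large $m$ is. Precisely, $\sum_jw_j\le5n/p$. The Brascamp--Lieb inequality bounds the fluctuations of the $\psi_j$ as if they were independent. Hence $p$ can be doubled in about $\sqrt{n/p}$ phases of $\sqrt{n/p}\,\epsilon^{-2}$ samples each. Trading the number of samples against their price is the principle behind Gaussian cooling \cite{CV} and multilevel Monte Carlo \cite{Giles}. We apply it to the boundary.

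\paragraph{Letting the center move.}
The thickness of a wall must stay proportional to its distance from the mean, which drifts. Moving the center changes the walls, and this moves the mean again. We show that a unit move of the center changes the distribution by only $\tO(p^{-1/2})$, so the feedback dies out. The key is the matrix inequality $\sum_jw_ja_ja_j^\top/h_j^2\preceq\frac{32}{p}\Sigma^{-1}$. We derive it from the centered logarithmic Brunn--Minkowski inequality of Liu, Sun and Xiong \cite{LSX}, which extends the symmetric case proved in \cite{OAIbm}.

\paragraph{Sampling with $\tO(p)$ products.}
In the coordinates of Algorithm \ref{alg:sample}, walls have thickness at least $1$ and $\mu$ has width $O(p)$. Hamiltonian dynamics relaxes in time of the order of the square root of the Poincar\'e constant \cite{LW,EL}, a fact also used in \cite{LPST}. We give a short proof for our chain. The harder task is to integrate with steps of size $1/\mathrm{polylog}$. The force can have norm $\sqrt n$, and we must rule out that it, or a higher derivative, aligns with a facet normal. Lee, Song and Vempala \cite{LSV} obtain such step sizes under an incoherence assumption, which a general polytope does not satisfy. We use stationarity instead. An integration by parts bounds each Taylor coefficient of a slack by the Jacobian of the flow, which is in turn bounded by those coefficients. The resulting inequality improves itself.

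\paragraph{Results used from the literature.}
\begin{enumerate}
\item[(F1)] (Brascamp--Lieb \cite{BL}) If $\mu\propto e^{-V}$ and $\nabla^2V\succ0$, then $\Var_\mu f\le\E_\mu|\nabla f|^2_{(\nabla^2V)^{-1}}$.
\item[(F2)] (Klartag \cite{Klartag}) A log-concave law on $\R^n$ with covariance $\Sigma$ satisfies the Poincar\'e inequality $\Var f\le C\log(n+1)\|\Sigma\|\,\E|\nabla f|^2$.
\item[(F3)] (Liu--Sun--Xiong \cite[Theorem 1.1]{LSX}) Let $P,P'\subset\R^d$ be convex bodies with centroid $0$ and support functions $h,h'$. For $t\in[0,1]$, the set $\{x:\ip xu\le h(u)^{1-t}h'(u)^t\text{ for all unit }u\}$ has volume at least $\Vol(P)^{1-t}\Vol(P')^t$.
\item[(F4)] (See \cite{LV07}) A real log-concave variable $X$ has density at most $1/\sd(X)$, and $\Pr(X\le\E X)\ge1/e$. A log-concave vector satisfies $\E|X|^4\le C(\E|X|^2)^2$ and $\Pr(|X|>t\sqrt{\E|X|^2})\le e^{1-t}$.
\item[(F5)] (Lotti--Romani \cite{LR}) For every $\gamma>0$ there is an integer $q$ such that an $n\times n$ matrix can be multiplied by an $n\times n^q$ matrix in $O(n^{1+q+\gamma})$ operations.
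\end{enumerate}

\paragraph{Organization of the rest of the paper.}
Section \ref{sec:sample} analyzes Algorithm \ref{alg:sample} under three hypotheses on the potential. Section \ref{sec:harden} verifies them along the schedule and proves Theorem \ref{thm:main}. Section \ref{sec:cor} proves Corollary \ref{cor:round} and Proposition \ref{prop:barrier}.

\section{Sampling from a soft polytope}\label{sec:sample}

Throughout this section we use the coordinates $y$. Then $V$ is the sum of a convex quadratic and of the functions $\psi_j=\exp(\ip{\alpha_j}{y}+\text{const})$, where the vectors $\alpha_j=\kappa L^\top a_j/h_j$ span $\R^n$. We assume
\begin{equation}\label{eq:hyp}
|\alpha_j|\le1\ \text{ for all }j,\qquad \E_\mu\nabla^2V\preceq I,\qquad \Var_\mu f\le T^2\,\E_\mu|\nabla f|^2\ \text{ for all }f.
\end{equation}
Let $\Pi=\mu\otimes N(0,I_n)$. The flow $\dot y=v$, $\dot v=-\nabla V(y)$ preserves $\Pi$. All polynomials in $y,v,\psi_1,\dots,\psi_m$ are $\Pi$-integrable, which justifies the integrations by parts below. In particular,
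\begin{equation}\label{eq:fisher}
\E|\nabla V|^2=\E\tr\nabla^2V\le n.
\end{equation}

\subsection{Bounding the Hessian}

For all real $u_j$, Cauchy--Schwarz gives $|\sum_ju_j\psi_j\alpha_j|^2_{(\nabla^2V)^{-1}}\le\sum_ju_j^2\psi_j$. So (F1) implies, for every state and without using \eqref{eq:hyp},
\begin{equation}\label{eq:BL}
\Var_\mu F(\psi_1,\dots,\psi_m)\le\E_\mu\sum_j\psi_j(\partial_jF)^2 .
\end{equation}

\begin{lemma}\label{lem:hess}
For $Q\ge\ell$ we have $(\E_\mu\|\nabla^2V\|^Q)^{1/Q}\le CQ^2$.
\end{lemma}

\begin{proof}
The quadratic part has Hessian at most $I$, so it suffices to bound $H=\sum_j\psi_j\alpha_j\alpha_j^\top$. We use the symmetrization argument of Huang and Tropp \cite{HT}. Write $\|M\|_q=(\E\tr|M|^q)^{1/q}$ and take an odd integer $q\in[Q,Q+2]$. Let $D=H-H'$, where $H'$ is an independent copy of $H$. The entries of $D^q$ have mean zero.

The derivative of $D^q$ in $\psi_j$ is $\sum_{i=0}^{q-1}D^i\alpha_j\alpha_j^\top D^{q-1-i}$. Since $i\mapsto|D^i\alpha_j|$ is log-convex, its Frobenius norm is at most $q|\alpha_j||D^{q-1}\alpha_j|$. Apply \eqref{eq:BL}, for $\mu\otimes\mu$, to every entry and then use H\"older's inequality:
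\[
\|D\|_{2q}^{2q}\le2q^2\,\E\tr(HD^{2q-2})\le2q^2\|H\|_q\|D\|_{2q}^{2q-2}.
\]
As $n^{1/2q}\le2$, we have $\|H\|_q\le2\|H\|_{2q}$ and $\|\E H\|_{2q}\le2$. By Jensen's inequality,
\[
\|H\|_{2q}\le2+\|D\|_{2q}\le2+2q\|H\|_{2q}^{1/2}.
\]
Hence $\|H\|_{2q}\le Cq^2$.
\end{proof}

\subsection{Bounding the error of a Taylor step}

\begin{lemma}\label{lem:taylor}
Let $y(t)$ be the exact trajectory started at $(y_0,v_0)\sim\Pi$, and let $\hat y(t)=\sum_{i=0}^ky_it^i$ be its Taylor polynomial. With probability at least $1-e^{-2\ell}$,
\[
|y(t)-\hat y(t)|+|y'(t)-\hat y'(t)|\le e^{-4\ell}\qquad\text{for all }t\in[0,\Delta].
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\|\nabla^2V(y_0)\|$ and $\rho_0=4\sqrt{1+\Lambda}$, and define the random variable
\[
\rho=\max\Big\{\rho_0,\ \max_{1\le i\le k}\max_j\big(k|\ip{\alpha_j}{y_i}|\big)^{1/i}\Big\}.
\]

\emph{Step 1: $\rho$ controls the Jacobian.} For complex $t$ with $|t|\le1/\rho$ we have $|\ip{\alpha_j}{\hat y(t)-y_0}|\le1$ for all $j$. So on the segment from $y_0$ to $\hat y(t)$ we have $|\psi_j|\le e\psi_j(y_0)$, and by Cauchy--Schwarz the complexified Hessian has norm at most $e\Lambda$.

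The matrix $J(t)=\partial y(t)/\partial(y_0,v_0)$ solves $\ddot J=-\nabla^2V(y(t))J$ with $J(0)=[I\ 0]$ and $\dot J(0)=[0\ I]$. Its Taylor coefficients $J_0,\dots,J_k$ do not change if $y(t)$ is replaced by $\hat y(t)$ in this equation. Let $M$ be the maximum norm of the modified solution on the disc $|t|\le1/\rho$. Integrating twice gives $M\le\sqrt{1+\rho^{-2}}+e\Lambda M/(2\rho^2)$, so $M\le2$. Cauchy's estimate yields
\begin{equation}\label{eq:J}
\|\partial y_i/\partial(y_0,v_0)\|=\|J_i\|\le2\rho^i\qquad(0\le i\le k).
\end{equation}

\emph{Step 2: the Jacobian controls $\rho$.} Let $\mathcal D=v\cdot\nabla_y-\nabla V\cdot\nabla_v$ be the derivative along the flow. Integrating by parts in $v$ and in $y$, the mixed second derivatives cancel. This gives the classical identity
\[
\E_\Pi[\phi\,\mathcal Dg]=\E_\Pi[\nabla_v\phi\cdot\nabla_yg-\nabla_y\phi\cdot\nabla_vg].
\]
Fix $j$ and regard $F_i=\ip{\alpha_j}{y_i}$ as a function of $(y_0,v_0)$. Then $iF_i=\mathcal DF_{i-1}$. Take $g=F_{i-1}$ and $\phi=F_i|F_i|^{q-2}$ with $q\ge2$. By \eqref{eq:J},
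\[
\E|F_i|^q\le4q\,\E\big[|F_i|^{q-2}\rho^{2i-1}\big],\qquad\text{and so}\qquad\E|F_i|^q\le(4q)^{q/2}\,\E\rho^{(2i-1)q/2}
\]
by H\"older's inequality. Put $Q=2k\ell$ and $\bar\rho=(\E\rho^Q)^{1/Q}<\infty$. Use the last bound with $q=Q/i$, and sum over $i$ and $j$:
\[
\bar\rho^{\,Q}\le\E\rho_0^Q+m\,\bar\rho^{\,Q}\sum_{i=1}^k\Big(\frac{4k^2Q}{\bar\rho}\Big)^{Q/(2i)}.
\]
If $\bar\rho\ge4ek^2Q$, the last term is at most $mke^{-\ell}\bar\rho^{\,Q}\le\frac12\bar\rho^{\,Q}$. Then $\bar\rho^{\,Q}\le2\E\rho_0^Q\le(CQ)^Q$ by Lemma \ref{lem:hess}. In either case $\bar\rho\le C\ell^4$. By Markov's inequality, $\Delta\le1/(4\rho)$ except with probability $e^{-Q}$.

\emph{Step 3: the error.} Let $G=|(v_0,\nabla V(y_0))|$. By \eqref{eq:fisher}, $G\le e^{3\ell/2}$ except with probability $2ne^{-3\ell}$. Since $y'(t)=J(t)(v_0,-\nabla V(y_0))$, \eqref{eq:J} gives $i|y_i|\le2\rho^{i-1}G$. Together with the Hessian bound of Step 1, this shows that the residual $\hat y''+\nabla V(\hat y)$ has norm at most $3k^2\rho G$ on the disc $|t|\le1/\rho$. The residual vanishes to order $k-1$ at $0$. By the Schwarz lemma its norm on $[0,1/(4\rho)]$ is at most $E:=12k^2\rho G4^{-k}$.

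Let $u=y-\hat y$. While $|u|\le1$, the Hessian between $\hat y$ and $y$ has norm at most $e^2\Lambda\le\rho^2$, and so $|u''|\le\rho^2|u|+E$. Since $u(0)=u'(0)=0$, Gronwall's inequality gives $|u|+|u'|\le E/\rho\le e^{-4\ell}$ on $[0,1/(4\rho)]$.
\end{proof}

\subsection{Mixing time of the ideal chain}

The \emph{ideal chain} is Algorithm \ref{alg:sample} with two changes. The Taylor step is replaced by the exact flow. The added noise is replaced by a \emph{kick}, which consists of one Metropolis move for $y$ with target $\mu$ and one for $v$ with target $N(0,I)$, each with proposal increment $N(0,\eta^2I)$. The ideal chain preserves $\mu$. Let $\mathcal K$ be its transition operator over all $100\ell$ rounds.

\begin{lemma}\label{lem:gap}
For every $f\in L^2(\mu)$ we have $\sd_\mu(\mathcal Kf)\le e^{-\ell}\sd_\mu(f)$.
\end{lemma}

\begin{proof}
Let $(y_t,v_t)$ be the stationary process that follows the flow and is kicked at times $\Delta,2\Delta,\dots$. Let $\mathcal P$ be the transition operator from $y_0$ to $y_\tau$, with $\tau$ uniform on $[0,6T]$. A round consists of $\frac12(I+\mathcal P)$ and one more Metropolis move in $y$, which is an $L^2$ contraction. It suffices to show that $\ip{f}{f-\mathcal Pf}\ge\frac1{24}$ whenever $\E f=0$ and $\|f\|_2=1$, since then $\|\frac12(I+\mathcal P)f\|_2^2\le1-\frac1{48}$.

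The functions $f=\nabla V\cdot\nabla g-\tr\nabla^2g$ with $g\in C_c^\infty$ are dense among mean-zero functions (see \cite{CFM}), so let $f$ have this form. Bochner's formula and the convexity of $V$ give $\E\|\nabla^2g\|_F^2\le1$. Also $\E|\nabla g|^2=\E fg\le T(\E|\nabla g|^2)^{1/2}$. Put
\[
\phi=v\cdot\nabla g,\qquad F=\mathcal D\phi=v^\top\nabla^2g\,v-\nabla V\cdot\nabla g .
\]
Then
\[
\|\phi\|_2\le T,\qquad\E|\nabla\phi|^2\le1+T^2,\qquad\E[F\mid y]=-f,\qquad\E F^2=1+2\E\|\nabla^2g\|_F^2\le3.
\]

A Metropolis move from $y$ to $y+\eta\zeta$ has stationary weight $\min\{\mu(y),\mu(y+\eta\zeta)\}$. By log-concavity this is at most $\mu(y+t\eta\zeta)$ for all $t\in[0,1]$. Integrating along the segment shows that the move changes $\phi$ by at most $\eta\sqrt{1+T^2}$ in $L^2$. The same holds for moves in $v$. There are at most $e^{\ell/4}$ kicks in $[0,6T]$, so together they change $\phi$ by at most $T$ in $L^2$. Therefore $\|\int_0^{6T}F(y_t,v_t)\,dt\|_2\le2\|\phi\|_2+T\le3T$, and
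\[
6T=-\int_0^{6T}\E\big[f(y_t)F(y_t,v_t)\big]dt\le3T+\sqrt3\int_0^{6T}\|f(y_t)-f(y_0)\|_2\,dt.
\]
By Cauchy--Schwarz, $\ip f{f-\mathcal Pf}=\frac12\E(f(y_\tau)-f(y_0))^2\ge\frac1{24}$.
\end{proof}

\subsection{Bounding the accuracy and the cost}

\begin{lemma}\label{lem:sampler}
Assume \eqref{eq:hyp}. On average over $x\sim\mu$, the output of Algorithm \ref{alg:sample} started at $x$ is within TV distance $e^{-\ell}$ of $\mathcal K(x,\cdot)$. Any $S$ runs with the same state and frame can be carried out with $\tO(p)$ multiplications of $A$, $A^\top$ or an $n\times n$ matrix by a matrix with $S$ columns, and $\tO(pmS)$ other operations.
\end{lemma}

\begin{proof}
Couple the two chains step by step, with the same velocities and durations, until they first differ. Before each step the ideal chain has law $\Pi$. By Lemma \ref{lem:taylor}, replacing the Taylor step by the exact flow before adding the noise costs at most $e^{-2\ell}+e^{-4\ell}/\eta$ in expected TV distance. The stationary rejection probability of the move in $y$ is
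\[
\E_\zeta\|\mu-\mu(\cdot+\eta\zeta)\|_{\rm TV}\le\eta\,\E|\zeta\cdot\nabla V|\le\eta\sqrt n
\]
by \eqref{eq:fisher}, and the same bound holds for $v$. Summing over at most $e^{\ell/4}$ steps proves the first claim.

Given $y_0,\dots,y_i$, the coefficient of $t^i$ in each $\psi_j(y(t))$ follows from the numbers $\ip{\alpha_j}{y_0},\dots,\ip{\alpha_j}{y_i}$ by the recursion for the exponential of a power series. This gives the coefficient of $t^i$ in $\nabla V(y(t))$, and hence $y_{i+2}$. So a step takes $O(k)$ products and $O(k^2m)$ other operations. A run has $\tO(p)$ steps, and shorter runs are padded with idle steps so that all $S$ runs advance together.
\end{proof}

\section{Hardening the walls}\label{sec:harden}

We now return to the coordinates $x$.

\subsection{Comparing the facets with the covariance}

The next lemma is the infinitesimal form of (F3) along translations.

\begin{lemma}\label{lem:facets}
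Let $l_1,\dots,l_m$ be nonconstant affine functions on $\R^d$ with distinct zero sets, and let $\Omega=\{l_j\ge0\ \forall j\}$ have nonempty interior. Let $W:\R^d\to[0,\infty)$ be convex, with bounded sublevel sets in $\Omega$. Let $X$ have density proportional to $e^{-W}\mathbf 1_\Omega$, and let $\nu_j$ be the density of $l_j(X)$ at $0$. Then
\[
\sum_j\frac{\nu_j}{\E\,l_j(X)}\,\nabla l_j\nabla l_j^\top\preceq\Cov(X)^{-1}.
\]
\end{lemma}

\begin{proof}
First let $P$ be a convex body with centroid $0$, covariance $\Gamma$, support function $h$ and surface area measure $S_P$. For small $y$, let $\mathcal I(y)$ be the relative entropy, with respect to the uniform law on $P$, of its exponential tilt with mean $y$. Then $\mathcal I(y)=\frac12|y|^2_{\Gamma^{-1}}+o(|y|^2)$. By the change of measure in Cram\'er's theorem, the convex body
\[
P'_q=\Big\{(x_1,\dots,x_q)\in P^q:\Big|\frac1q\sum_ix_i-y\Big|\le q^{-1/3}\Big\}
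\]
has volume $\Vol(P)^qe^{-q\mathcal I(y)+o(q)}$ as $q\to\infty$. By symmetry its centroid is $(y_q,\dots,y_q)$, and $y_q\to y$.

Apply (F3) to $P^q$ and to the centered translate of $P'_q$, which lies in $(P-y_q)^q$. Keep only the directions that lie in a single factor, take $q$th roots, and let $q\to\infty$. We find that
\[
P_t=\Big\{x:\ip xu\le h(u)\Big(1-\frac{\ip uy}{h(u)}\Big)^t\ \text{for all unit }u\Big\}
\]
has volume at least $\Vol(P)e^{-t\mathcal I(y)}$. Minkowski's first inequality gives
\[
\log\frac{\Vol(P_t)}{\Vol(P)}\le\frac1{\Vol(P)}\int(h_{P_t}-h)\,dS_P .
\]
Dividing by $t$ and letting $t\to0$,
\[
\mathcal I(y)\ge-\frac1{\Vol(P)}\int h(u)\log\Big(1-\frac{\ip uy}{h(u)}\Big)dS_P(u).
\]
Since $\int u\,dS_P=0$, comparing the second-order terms in $y$ yields
\begin{equation}\label{eq:body}
\frac1{\Vol(P)}\int\frac{uu^\top}{h(u)}\,dS_P(u)\preceq\Gamma^{-1}.
\end{equation}

Now apply \eqref{eq:body} to the centered translate of $\{(x,x')\in\Omega\times\R^q:|x'|\le1-W(x)/q\}$. Its covariance is block diagonal, and its $x$-marginal is proportional to $(1-W/q)_+^q\mathbf 1_\Omega$. On the left of \eqref{eq:body} keep only the flat pieces $\{l_j=0\}$ of the boundary. This gives the lemma for that marginal. Finally let $q\to\infty$, using $(1-W/q)_+^q\le e^{-W}$ and dominated convergence.
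\end{proof}

\subsection{Properties of calibrated states}

\begin{lemma}\label{lem:cal}
Every calibrated state has the following properties.
\begin{enumerate}
\item[(a)] $\sum_jw_j\le5n/p$.
\item[(b)] $\sd(s_j)\le12h_j$ for all $j$.
\item[(c)] $w_j\le1$ for all $j$, and $\sum_jw_ja_ja_j^\top/h_j^2\preceq\frac{32}{p}\Sigma^{-1}$.
\item[(d)] The numbers $\tilde w_j=\E[(1+|z_j|)^2\psi_j]$ satisfy $\sum_j\tilde w_j\le C\ell^2n/p$ and $\sum_j\tilde w_ja_ja_j^\top/h_j^2\preceq\frac{C\ell^2}{p}\Sigma^{-1}$.
\item[(e)] $\sd(|x|^2)\le C\min\{\sqrt n/\lambda,\ nR^2\}$.
\item[(f)] The hypotheses \eqref{eq:hyp} hold for every frame $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Integration by parts gives $\E\ip{x-\bar x}{\nabla V}=n$. Since $\log\psi_j$ is affine, this reads
\[
\sum_j\Cov(\psi_j,\log\psi_j)+\lambda\tr\Sigma=n,
\]
and every term is nonnegative. Calibration gives $\E\log\psi_j\le-p/2$. By Jensen's inequality, $\Cov(\psi_j,\log\psi_j)\ge w_j(\log w_j+p/2)$, which is at least $pw_j/4$ if $w_j\ge e^{-p/4}$. Hence $\sum_jw_j\le4n/p+me^{-p/4}\le5n/p$.

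(b) By (F4), the event $s_j\le s_j(\bar x)-\sd(s_j)/4$ has probability at least $1/e-1/4>1/10$. If $\sd(s_j)>12h_j$, then $s_j\le-h_j$ on this event. So $w_j\ge e^p/(10m)$, contradicting (a).

(c) We realize the soft walls as facets in a larger space. On $\R^n\times\R^m$ take
\[
l_j(x,\xi)=\xi_j-\log\psi_j(x),\qquad W(x,\xi)=\frac\lambda2|x|^2+\sum_j(e^{\xi_j}-\xi_j).
\]
Under the law in Lemma \ref{lem:facets}, $x$ has law $\mu$. Given $x$ we have $e^{\xi_j}=\psi_j+\mathcal E_j$, with independent standard exponential variables $\mathcal E_j$. Thus $l_j=\log(1+\mathcal E_j/\psi_j)$, and $\nu_j=\E\psi_j=w_j$. By calibration and (b),
\[
1\le\E\log\mathcal E_j+\E z_j\le\E\,l_j\le\log(2m)+\E|z_j|\le15p.
\]
The variable $l_j\ge0$ is log-concave, so $\Pr(l_j>t)\le e^{-\nu_jt}$. Hence $w_j\le1/\E\,l_j\le1$.

Fix $u\in\R^n$, and let $f=\ip{\Sigma^{-1}u}{x}$ and $\zeta_j=\Cov(\xi_j,f)$. Then $(u,\zeta)$ is the covariance of $(x,\xi)$ with the linear function $f$. Its squared length in the inverse covariance of $(x,\xi)$ is therefore $\Var f=|u|^2_{\Sigma^{-1}}$. Lemma \ref{lem:facets} gives
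\begin{equation}\label{eq:lift}
\sum_jw_j\Big(\zeta_j-\frac{p\ip{a_j}u}{h_j}\Big)^2\le15p\,|u|^2_{\Sigma^{-1}}.
\end{equation}
It remains to bound $\zeta$. We have $\E[\xi_j\mid x]=g(\psi_j)$ with $g(t)=\E\log(t+\mathcal E_j)$, and
\[
0\le g'(t)\le\E\frac1{2\sqrt{t\mathcal E_j}}\le\frac1{\sqrt t}.
\]
By \eqref{eq:BL}, $\Var\sum_j\zeta_jg(\psi_j)\le|\zeta|^2$. So $|\zeta|^2=\Cov(\sum_j\zeta_jg(\psi_j),f)\le|\zeta|\,|u|_{\Sigma^{-1}}$. Combined with \eqref{eq:lift} and $w_j\le1$, this gives $p^2\sum_jw_j\ip{a_j}u^2/h_j^2\le(30p+2)|u|^2_{\Sigma^{-1}}$.

(d) If $z_j>2\ell$ then $(1+|z_j|)^2\psi_j\le e^{-\ell}$. Otherwise $(1+|z_j|)^2\le C\ell^2+2\psi_j$. By \eqref{eq:BL} and (c), $\E\psi_j^2\le w_j+w_j^2\le2w_j$. Hence $\tilde w_j\le C\ell^2w_j+e^{-\ell}$. Now use (a), (b), (c) and $me^{-\ell}\le1/p$.

(e) Since $\ip{a_j}x\ge-s_j(x)$, we have $\ip x{\nabla\psi_j}\ge-z_j\psi_j$. The identity $\E\ip x{\nabla V}=n$ then gives $\lambda\E|x|^2\le n+\sum_j\tilde w_j\le Cn$. For $\lambda>0$, (F1) yields $\Var|x|^2\le4\E|x|^2/\lambda\le Cn/\lambda^2$. For the other bound, (b) and calibration show that $\bar x+\frac1{24}\Sigma^{1/2}B\subseteq K$. So $\E|x|^2\le CnR^2$, and (F4) applies.

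(f) By (b), $|\alpha_j|\le24\kappa$. By (F1), $\lambda\Sigma\preceq I$. With (c), the expected Hessian in the coordinates $y$ is
\[
\kappa^2L^\top\Big(\sum_jw_j\frac{a_ja_j^\top}{h_j^2}+\frac\lambda{p^2}I\Big)L\preceq C\kappa^2I .
\]
The covariance of $y$ is at most $4p^2\kappa^{-2}I$, so (F2) gives the Poincar\'e inequality with $T=p\ell$.
\end{proof}

\subsection{Bounding the change in one phase}

\begin{lemma}\label{lem:phase}
Suppose that state $i$ is centered and $|c_{i+1}-\bar x_i|_{\Sigma_i^{-1}}\le\frac1{400}$. Then state $i+1$ is centered, $\frac12\Sigma_i\preceq\Sigma_{i+1}\preceq2\Sigma_i$, and $\|\mu_i-\mu_{i+1}\|_{\rm TV}\le10^{-3}$.
\end{lemma}

\begin{proof}
Interpolate $\log p$, $\lambda$ and $c$ linearly over $t\in[0,1]$. Symbols without the argument $t$ refer to $t=0$. Let $u=c_{i+1}-c_i$, so that $|u|_{\Sigma^{-1}}\le\frac1{80}$. By Lemma \ref{lem:cal}(b), $|h_j(t)-h_j|\le0.15h_j$, so $c(t)$ stays in the interior of $K$. Let $t^*$ be the largest time up to which the state is calibrated and $\frac12\Sigma\preceq\Sigma(t)\preceq2\Sigma$. Along the path, with all terms evaluated at time $t$,
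\[
\dot V=-\sum_j\Big(\frac{\dot p}{p}+\frac{\ip{a_j}u}{h_j}\Big)z_j\psi_j+\frac{\dot\lambda}2|x|^2.
\]
As a function of $\psi_j$, the product $z_j\psi_j$ has derivative $z_j-1$. For $t\le t^*$, \eqref{eq:BL} and Lemma \ref{lem:cal}(d),(e) therefore give
\[
\sd_t(\dot V)\le C\ell\sqrt{\frac np}\,\frac{\dot p}p+\frac{C\ell}{\sqrt p}+C|\dot\lambda|\min\Big\{\frac{\sqrt n}\lambda,nR^2\Big\}\le C\Big(\kappa+\frac1{\sqrt{C_1}}\Big)=:\delta .
\]
The second inequality is the definition of the schedule. We can make $\delta\le10^{-3}$ as small a constant as we wish.

For any fixed function $f$ we have $\frac d{dt}\E_tf=-\Cov_t(f,\dot V)$. By Cauchy--Schwarz and (F4), for $t\le t^*$,
\[
\|\mu(t)-\mu\|_{\rm TV}\le\delta,\qquad|\bar x(t)-\bar x|_{\Sigma^{-1}}\le2\delta,\qquad e^{-C\delta}\Sigma\preceq\Sigma(t)\preceq e^{C\delta}\Sigma.
\]
In particular $|s_j(\bar x(t))-h_j|\le12h_j(\frac1{100}+2\delta)\le0.15h_j$. So the conditions defining $t^*$ hold strictly at $t^*$, and by continuity $t^*=1$. Finally,
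\[
|c_{i+1}-\bar x(1)|_{\Sigma(1)^{-1}}\le\sqrt2\Big(\frac1{400}+2\delta\Big)\le\frac1{100}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ends}
State $0$ is centered and has the frame $\lambda_0^{-1/2}I$. The law $\mu_0$ is within TV distance $e^{-\ell}$ of $N(0,I/\lambda_0)$, and $1-e^{-\ell}\le Z_0(\lambda_0/2\pi)^{n/2}\le1$. If state $N$ is calibrated, then $Y=\mathbf 1_Ke^{V_N}$ satisfies $0\le Y\le e$ and $\E_{\mu_N}Y=\Vol(K)/Z_N\ge\frac12$.
\end{lemma}

\begin{proof}
In state $0$ we have $h_j=b_j\ge r|a_j|$. So under $N(0,I/\lambda_0)$,
\[
\E\sum_j\psi_j\le\exp\Big(-p_0+\frac{p_0^2}{2\lambda_0r^2}\Big)=e^{-p_0/2}.
\]
This gives the bound on $Z_0$. It also shows that the density of $\mu_0$ with respect to the Gaussian is within $Ce^{-p_0/4}$ of $1$ in $L^2$. The other claims about state $0$ follow by Cauchy--Schwarz.

In state $N$ we have $\lambda=0$, and $\psi_j\le1/m$ on $K$, so $Y\le e$. The set $\{z_j\ge-\ell\ \forall j\}$ is the dilate of $K$ about $c_N$ by the factor $1+\ell/p_N$. Its volume is at most $e^{\ell/p_0}\Vol(K)\le1.5\Vol(K)$. Outside it some $\psi_j$ exceeds $e^\ell/m$, which has probability at most $0.1$ by Lemma \ref{lem:cal}(a). Since $e^{-V_N}\le1$, we get $0.9Z_N\le1.5\Vol(K)$.
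\end{proof}

\subsection{Estimating moments and moving the seeds}

Points in a batch share their seed, so they need not be close to independent in TV distance. We use only the following consequence of Lemmas \ref{lem:gap}, \ref{lem:sampler} and \ref{lem:cal}(f). Suppose that the state is calibrated, $L$ is a frame, and the seed $X$ has law $\mu$. Then, except on an event of probability $Se^{-\ell}$, a batch of size $S$ agrees with an \emph{ideal batch}, whose points are i.i.d.\ with law $\mathcal K(X,\cdot)$ given $X$. The average $\hat f$ of a function $f$ over an ideal batch satisfies
\begin{equation}\label{eq:batch}
\E\hat f=\E_\mu f,\qquad\Var\hat f\le\Big(\frac1S+e^{-2\ell}\Big)\Var_\mu f\le\frac2S\Var_\mu f .
\end{equation}

\begin{lemma}\label{lem:moments}
In this setting, use coordinates in which $\bar x=0$ and $\Sigma=I$. Let $0\le Y\le e$ be a function and $\delta>0$ a constant. For $S\ge C_\delta n\ell^3$, the batch averages of $Y$, $Yx$ and $Yxx^\top$ are within $\delta$ of their expectations under $\mu$, in operator norm, except with probability $O(Se^{-\ell})$.
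\end{lemma}

\begin{proof}
We may use an ideal batch. Let $M(x)=Y(x)(1,x)(1,x)^\top\mathbf 1\{|x|\le2\ell\sqrt n\}$. By (F4), the truncation changes the expectation by $O(e^{-\ell/2})$ in operator norm, and it affects no point of the batch except with probability $Se^{-\ell}$. Lemma \ref{lem:gap}, applied to each entry, gives $\E\|\mathcal KM(X)-\E_\mu M\|_F^2\le Cn^2e^{-2\ell}$. So this difference has norm at most $\delta/3$ except with probability $e^{-\ell}$. Given such a seed, the matrices in the batch are i.i.d.\ and positive semidefinite, with norm $O(n\ell^2)$ and mean of norm $O(1)$. The matrix Bernstein inequality \cite{Tropp} completes the proof.
\end{proof}

\begin{lemma}\label{lem:move}
Suppose that states $i$ and $i+1$ are calibrated, that $L$ is a frame for both, and that $\|\mu_i-\mu_{i+1}\|_{\rm TV}\le10^{-3}$. Then Steps \ref{l:med} and \ref{l:move} turn a seed with law $\mu_i$ into one whose law is within TV distance $O(\ell e^{-\ell})$ of $\mu_{i+1}$.
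\end{lemma}

\begin{proof}
The set $G=\{|\log(\mu_{i+1}/\mu_i)|\le1\}$ has $\mu_i(G)\ge0.99$. By Lemma \ref{lem:gap}, $\mathcal K(X,G)\ge0.9$ except with probability $e^{-\ell}$. In that case, except with probability $e^{-\ell}$, more than half of an ideal batch lies in $G$. Since $G$ is the preimage of an interval under $V_{i+1}-V_i$, the selected point then lies in $G$.

The selected point is one of $C\ell$ points with law $\mu_i$, so on $G$ its density is at most $C\ell\mu_i\le eC\ell\mu_{i+1}$. Its law is thus within $O(\ell e^{-\ell})$ of a law whose density with respect to $\mu_{i+1}$ is $O(\ell)$. Now apply Lemmas \ref{lem:sampler} and \ref{lem:gap} to $\mu_{i+1}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{The invariant.} Call \emph{history} everything computed from seeds that have been removed from the pool. The centers and frames are functions of the history. We claim that, up to a coupling that fails with total probability at most $e^{-\ell/2}$, the following holds at the start of each phase $i\le N$: state $i$ is centered, $L$ is a frame for it, and given the history the seeds in the pool are independent with law $\mu_i$.

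Lemma \ref{lem:ends} gives this for $i=0$. Assume it for $i$. By Lemma \ref{lem:moments} with $Y=1$, Step \ref{l:mom} yields $|c_{i+1}-\bar x_i|_{\Sigma_i^{-1}}\le\frac1{400}$ and $\frac12\Sigma_i\preceq LL^\top\preceq2\Sigma_i$. By Lemma \ref{lem:phase}, state $i+1$ is centered, $L$ is a frame for both states, and the two laws are within TV distance $10^{-3}$. The remaining seeds have not been looked at, and they are moved with independent randomness. So Lemma \ref{lem:move} gives the invariant for $i+1$. There are at most $e^{\ell/4}$ runs of Algorithm \ref{alg:sample} in total, and each accounts for an error $O(\ell e^{-\ell})$. This budget also lets us treat every batch as ideal.

\medskip\noindent
\textbf{Accuracy.} Let $M_i=\int e^{-(V_i+V_{i+1})/2}$. Given the preceding history, $U_i$ has mean $M_i/Z_i$ and $D_i$ has mean $M_i/Z_{i+1}$ for $i<N$. This is the geometric bridge estimator of \cite{MW}. For both averaged functions, the ratio of the second moment to the squared mean is
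\[
\frac{Z_iZ_{i+1}}{M_i^2}=\Big(\int\sqrt{\mu_i\mu_{i+1}}\Big)^{-2}\le(1-10^{-3})^{-2}.
\]
By Lemma \ref{lem:ends}, $U_N$ has mean $\Vol(K)/Z_N$, and the corresponding ratio is at most $2e$.

Divide each $U_i$ and each $D_i$ by its conditional mean. By \eqref{eq:batch} and successive conditioning, the product of the normalized $U_i$ has mean $1$ and second moment at most $\prod_i(1+C/S_i)\le e^{C\kappa\epsilon^2}$. The same holds for the $D_i$. By Chebyshev's inequality, both products lie in $1\pm\epsilon/4$ with probability at least $0.9$. The conditional means telescope to $\Vol(K)/Z_0$, and $Z_0$ is given by Lemma \ref{lem:ends}. So the output is in $(1\pm\epsilon)\Vol(K)$ with probability at least $\frac34$.

\medskip\noindent
\textbf{Running time.} By \eqref{eq:phases}, $N=\tO(\sqrt n)$. So phase $i$ makes $\tO(n+S_i)$ runs of Algorithm \ref{alg:sample}, in $O(1)$ groups that each share a state and a frame. Each run uses $\tO(p_i)$ products. Summing over $p=p_0,2p_0,4p_0,\dots$, the number of products is
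\[
\sum_p\tO\Big(\sqrt{\frac np}\cdot p\cdot\Big(n+\sqrt{\frac np}\,\epsilon^{-2}\Big)\Big)=\sum_p\tO\big(n^{3/2}\sqrt p+n\epsilon^{-2}\big)=\tO(n^2+n\epsilon^{-2}).
\]
This count is unchanged if every group is padded to at least $n$ runs. Cutting the matrices into $n\times n$ blocks, a product then costs $O(mn^{\omega-2})$ operations in amortized terms. The other work in Lemma \ref{lem:sampler} is $\tO(m)$ per product. Empirical covariances and Cholesky factors cost $\tO(n^\omega)$ per phase. This proves (i).

For (ii), take $q$ from (F5). If $\epsilon^{-2}<n^q$, then (i) already gives $\tO(mn^{\omega+q})$. Otherwise $S_i\ge n^q$ for all $i$, so by (F5) the $\tO(n\epsilon^{-2})$ products of Steps \ref{l:up}, \ref{l:down} and \ref{l:last} cost $O(mn^\gamma)$ operations each. All other steps cost $\tO(mn^\omega)$ in total.
\end{proof}

\section{Proofs of the corollary and of the barrier}\label{sec:cor}

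\begin{proof}[Proof of Corollary \ref{cor:round}]
Run Algorithm \ref{alg:volume} without Steps \ref{l:up}, \ref{l:down} and \ref{l:last}, and with $C\ell$ extra seeds. This takes $\tO(mn^\omega)$ operations. Up to an error $e^{-\ell/2}$, it ends with a frame for $\mu_N$ and with independent seeds of law $\mu_N$. Let $Y$ be as in Lemma \ref{lem:ends}. The uniform law on $K$ is $\pi=Y\mu_N/\E Y$.

To sample, accept each extra seed $x$ with probability $Y(x)/e$, and return the first accepted one. Its law is $\pi$, and each trial succeeds with probability at least $1/(2e)$.

To round, use coordinates in which $\mu_N$ is isotropic. Since $\pi\le2e\mu_N$, every one-dimensional marginal of $\pi$ has second moment at most $2e$ and, by (F4), density at most $2e$. So its variance lies between two positive constants. Lemma \ref{lem:moments} with a small $\delta$ therefore gives the mean and covariance of $\pi$ to any prescribed constant relative accuracy. Subtracting the estimated mean and multiplying by the inverse Cholesky factor of the estimated covariance puts $K$ in 2-isotropic position.
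\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Let the additive term be $m^q$ with $q\ge2$, and put $t=\lceil\epsilon^{-1/q}\rceil$. The Cartesian power $K^t$ has dimension $tn$ and $tm$ inequalities, and it lies between balls of radii $r$ and $\sqrt t\,R$. Estimate its volume with relative error $t\epsilon/8\le\frac14$ and take the $t$th root. The result is within a factor $1\pm\epsilon$ of $\Vol(K)$. The number of operations is
\[
\tO\big(t^{\alpha+\beta-2}m^\alpha n^\beta\epsilon^{-2}+(tm)^q\big)=\tO\big(\mathrm{poly}(m)\,\epsilon^{-2+\theta}\big),\qquad\theta=\frac{2-\alpha-\beta}{q}.\qedhere
\]
\end{proof}

\end{document}
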